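\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\DB}{\underline{\Omega}^0}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lct}{lct}

\title[Valuatively log canonical singularities]{On the Du Bois property of valuatively log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

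\begin{abstract}
We prove that valuatively log canonical singularities, also called pseudo-lc singularities, are Du Bois in every dimension. The same holds for finite unions of centers of divisors with small log discrepancy. This extends theorems of Koll\'ar and Kov\'acs to normal varieties that may carry no log canonical boundary. As applications, we show that normalizations of such centers, and images of potentially log canonical klt varieties, are valuatively log canonical. The main tool is a rounding procedure for anticanonical divisors that needs no Fano type hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Many arguments about degenerations of projective varieties rest on the surjectivity of the maps $H^i(X,\CC)\to H^i(X,\cO_X)$. This surjectivity holds when $X$ has Du Bois singularities, so it is important to know which singularities of birational geometry are Du Bois. The fundamental result is due to Koll\'ar and Kov\'acs.

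\begin{thm}[\cite{KK10}]\label{thm: KK}
Let $(X,B)$ be a log canonical pair. Then $X$ and every union of log canonical centers of $(X,B)$ are Du Bois.
\end{thm}

\noindent Theorem~\ref{thm: KK} has been extended to quasi-log canonical pairs (\cite{FL22}), to log canonical generalized pairs (\cite{LX23,CHLX23}), and to centers of divisors whose log discrepancy is small but positive (\cite{KK22}).

There are two ways to define log canonicity when $K_X+B$ is not $\RR$-Cartier. De Fernex and Hacon (\cite{dFH09}) ask for a single boundary $\Delta\geq B$ such that $(X,\Delta)$ is log canonical; Theorem~\ref{thm: KK} then applies directly. Boucksom, de Fernex and Favre (\cite{BdFF12}) and Hashizume (\cite{Has20}) let the boundary vary. They define the log discrepancy $A_{X,B}(E)$ of a divisor $E$ over $X$ as the supremum of its log discrepancies with respect to all local boundaries $\Delta\geq B$. The pair is \emph{valuatively log canonical}, or \emph{pseudo-lc}, if $A_{X,B}(E)\geq 0$ for all $E$ (see Definition~\ref{def: vlc}).

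The second class is strictly larger (\cite{Zha14}, \cite[Example~4.11]{Has20}). Its isolated singularities are exactly those of volume zero (\cite{BdFF12}), and it contains the pairs underlying log canonical generalized pairs (\cite[Proposition~4.12]{Has20}). Its Cohen--Macaulay members are Du Bois by the criterion of \cite{KSS10}. To our knowledge, the Du Bois property of the whole class has remained open. We prove it here.

\begin{thm}\label{thm: main}
For every positive integer $n$ there is a number $\delta_n>0$ with the following property. Let $X$ be a normal variety of dimension $n$ and $B$ an effective $\RR$-divisor such that $(X,B)$ is valuatively log canonical. Then
\begin{enumerate}[leftmargin=*]
\item[(i)] $X$ is Du Bois, and
\item[(ii)] if $E_1,\dots,E_r$ are divisors over $X$ with $A_{X,B}(E_j)<\delta_n$, then the reduced union of their centers is Du Bois.
\end{enumerate}
In particular, $\lfloor B\rfloor$ is Du Bois.
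\end{thm}

\noindent As in \cite{KK10}, \cite[Chapter~6]{Kol13} and \cite{FL22}, the proof stratifies the non-klt locus and applies subadjunction to the strata. The difficulty is that $A_{X,B}$ is only a limit of log discrepancy functions. The approximating pairs need not be log canonical, and a priori the limit may vanish only at non-divisorial valuations, so that there is no divisor on which to perform adjunction.

We overcome this in two steps. First, we construct sub-log canonical anticanonical divisors, with arbitrarily small negative part, for which prescribed divisors of small log discrepancy become log canonical places (Proposition~\ref{prop: criterion}). Raising coefficients by means of the ACC for log canonical thresholds is a familiar device (\cite{Bir19,KK22}). Here it is arranged so that the required anticanonical minimal model program is an ordinary klt one. Second, we show that sequences of such divisors descend along fibrations (Proposition~\ref{prop: descent}). The canonical bundle formula does not apply to them directly, because they need not be effective on the generic fibre.

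In Section~\ref{sec: appl} we deduce that the normalization of a center as in Theorem~\ref{thm: main}~(ii) is valuatively log canonical, and we prove the same for images of potentially log canonical klt varieties. We do not address whether every valuatively log canonical pair underlies a log canonical generalized pair.

\medskip

\noindent{\bf Notation and Conventions.} The ground field is $\CC$. Varieties are irreducible, and closed subsets carry the reduced structure. A \emph{contraction} is a projective morphism $f\colon V\to Z$ with $f_*\cO_V=\cO_Z$. A \emph{divisor over} $V$ is a prime divisor on a normal birational model that is proper over $V$, identified with its valuation.

If $K_V+D$ is $\QQ$-Cartier, then $A_D(E)$ is the log discrepancy of $E$ with respect to $(V,D)$; we write $A_V$ when $D=0$. The divisor $D$ is \emph{sub-lc} (resp.~\emph{sub-klt}) if $A_D\geq 0$ (resp.~$A_D>0$). Its crepant pullback to a higher model $Y$ is denoted by $D_Y$.

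We call a $\QQ$-divisor $D$, effective or not, \emph{anticanonical} if $K_V+D\sim_\QQ 0$. If $V$ is projective over an affine variety, then such a $D$ has a crepant transform $D_Y$ on every birational model $Y$ that is projective over the same base. It is anticanonical and has the same log discrepancies as $D$.

\section{Preliminary}

\subsection{Valuatively log canonical pairs}

\begin{defn}[\cite{BdFF12,Has20}]\label{def: vlc}
Let $X$ be a normal variety and $B$ an effective $\RR$-divisor. For a divisor $E$ over $X$, set
\[
A_{X,B}(E)=\sup_{U,\Delta}A_\Delta(E).
\]
Here $U$ runs over the affine open subsets meeting the center of $E$, and $\Delta\geq B|_U$ runs over the $\QQ$-divisors with $K_U+\Delta$ $\QQ$-Cartier. The pair $(X,B)$ is \emph{valuatively log canonical} if $A_{X,B}(E)\geq 0$ for all $E$. When $B=0$ we say this of $X$.
\end{defn}

\begin{rmk}\label{rmk: affine}
If $X$ is affine, it suffices to use anticanonical divisors $\Delta\geq B$ on $X$ itself. Indeed, after shrinking $U$, the divisor $\Delta$ is anticanonical and extends to an anticanonical divisor on $X$. We may then add a large multiple of $\dv g$, where $g$ vanishes on $X\setminus U$ but not on the whole center of $E$.
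\end{rmk}

\subsection{Du Bois pairs}

For a closed subset $T$ of a reduced scheme $N$, let $\DB_{N,T}$ be the zeroth graded piece of the Du Bois complex of the pair. The pair is \emph{Du Bois} if the natural map $\cI_T\to\DB_{N,T}$ is a quasi-isomorphism, and $N$ is Du Bois if $(N,\emptyset)$ is. We use the following facts; see \cite{Kov11} and \cite[Chapter~6]{Kol13}.

\begin{enumerate}[leftmargin=*]
\item[(D1)] For closed $T\subset N'\subset N$ there is a distinguished triangle $\DB_{N,N'}\to\DB_{N,T}\to\DB_{N',T}\xrightarrow{+1}$. If $N$ and $(N,T)$ are Du Bois, then so is $T$.
\item[(D2)] If $N$ is normal, then $h^0(\DB_{N,T})=\cI_T$. Simple normal crossing pairs are Du Bois.
\item[(D3)] A proper morphism $\nu\colon M\to N$ induces a map $\DB_{N,T}\to R\nu_*\DB_{M,\nu^{-1}(T)}$, compatible with the ideal sheaves. It is a quasi-isomorphism if $\nu$ is finite, and bijective over $N\setminus T$.
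\item[(D4)] If $\cI_T\to\DB_{N,T}$ has a left inverse in the derived category, then $(N,T)$ is Du Bois.
\end{enumerate}

\subsection{Results from birational geometry}

We use the following results of \cite{BCHM10} for a $\QQ$-factorial klt pair that is projective over a quasi-projective base. If the morphism to the base is birational, then the minimal model program (MMP) with scaling ends with a relatively semiample log canonical divisor. If the log canonical divisor is not relatively pseudo-effective, then it ends with a Mori fibre space. Finally, any finite set of exceptional divisors of log discrepancy less than one is the set of exceptional divisors of a $\QQ$-factorial projective birational model.

By the ACC for log canonical thresholds (\cite{HMX14}), we can fix a rational number $0<\delta_n<1/2$ with the following property. If $Y$ is $\QQ$-factorial of dimension $n$ and $\Gamma$ is a reduced divisor, then
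\begin{equation}\label{eq: ACC}
(Y,(1-2\delta_n)\Gamma)\text{ is klt}\quad\Longrightarrow\quad (Y,\Gamma)\text{ is lc}.
\end{equation}
This is the constant of Theorem~\ref{thm: main}.

For a graded sequence of ideals $\fb_\bullet$ on a klt variety $Y$, write $v(\fb_\bullet)=\inf_m v(\fb_m)/m$. Then
\begin{equation}\label{eq: lct}
\lct(\fb_\bullet):=\sup_m m\lct(\fb_m)=\inf_v A_Y(v)/v(\fb_\bullet),
\end{equation}
where the infimum may be taken over divisorial valuations; see \cite{JM12,Xu20}.

\begin{thm}[{\cite[Theorem~1.1]{Xu20}}]\label{thm: Xu}
Over an algebraically closed field of characteristic zero, if $\lct(\fb_\bullet)$ is finite, then it equals $A_Y(v)/v(\fb_\bullet)$ for a quasi-monomial valuation $v$.
\end{thm}

We need the canonical bundle formula in the following form. Let $h\colon V\to U$ be a contraction of normal varieties, projective over an affine variety $Z$. Let $D$ be a sub-klt anticanonical divisor on $V$ whose horizontal part is effective. For a divisor $Q$ over $U$, set
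\[
a_D(Q)=\min_P A_D(P)/m_P,
\]
where $P$ runs over the divisors over $V$ with $\ord_P|_{\CC(U)}=m_P\ord_Q$ for some integer $m_P\geq 1$. By \cite[Theorem~0.2]{Amb04} (see also \cite[Theorem~3.6]{FG14}), there are a projective resolution $U'\to U$ and a sub-klt divisor $B'$ on $U'$ such that $A_{B'}=a_D$ and $-(K_{U'}+B')$ is nef over $Z$.

\begin{lem}\label{lem: cbf}
In this situation, let $H\geq 0$ be an ample Cartier divisor on $U$, let $\epsilon>0$ be rational, and let $\cQ$ be a finite set of divisors over $U$. Then there is a sub-klt anticanonical divisor $C$ on $U$ such that $A_C(Q)\leq a_D(Q)+\epsilon\ord_QH$ for all $Q$, and $A_C(Q)\geq a_D(Q)-\epsilon$ for $Q\in\cQ$. If $U=Z$, one can take $H=0$.
\end{lem}

\begin{proof}
Let $H'$ be the pullback of $H$ to $U'$. The divisor $-(K_{U'}+B')+\epsilon H'$ is nef and big over $Z$. By Kodaira's lemma and Bertini's theorem, it is $\QQ$-linearly equivalent to a divisor $R\geq 0$ such that $B'+R$ is sub-klt and $\ord_QR\leq\epsilon$ for $Q\in\cQ$. Let $C$ be the pushforward of $B'+R-\epsilon H'$.
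\end{proof}

\section{Almost complements}

In this section we replace the condition of Definition~\ref{def: vlc}, which concerns one divisor at a time, by a condition that is uniform in the divisor and suited to adjunction.

\begin{defn}
Let $V$ be a normal variety that is projective over an affine variety. An \emph{almost complement} on $V$ is a sequence $D_\bullet=(D_i)_{i\geq 1}$ of sub-lc anticanonical divisors such that
\[
D_i\geq-\epsilon_iG
\]
for a fixed effective divisor $G$ and positive rational numbers $\epsilon_i\to 0$. A divisor $E$ over $V$ is \emph{null} if $A_{D_i}(E)\to 0$. The centers of null divisors are called the \emph{centers} of $D_\bullet$.
\end{defn}

\begin{rmk}\label{rmk: klt}
(a) By enlarging $G$, we always take it Cartier. If $V$ is birational over the affine base, we take it principal.

(b) There is a sub-klt anticanonical divisor $D^0$ on $V$: on a resolution, write $-K$ as an ample divisor minus an effective one, and choose the ample part general with small coefficients. Replacing $D_i$ by $(1-\epsilon_i)D_i+\epsilon_iD^0$ for $i\gg0$ makes the $D_i$ sub-klt and does not change $\limsup_i A_{D_i}(E)$ for any $E$.
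\end{rmk}

The main result of this section is the following criterion.

\begin{prop}\label{prop: criterion}
Let $X$ be a normal affine variety of dimension $n$, let $S$ be a finite set of divisors over $X$, and let $a<\delta_n$. Suppose that for every divisor $F$ over $X$ and every $\epsilon>0$ there is an effective anticanonical divisor $\Delta$ with
\[
A_\Delta(F)>-\epsilon\quad\text{and}\quad A_\Delta(E)\leq a\ \text{ for all }E\in S.
\]
Then $X$ has an almost complement with $A_{D_i}(E)=0$ for all $i$ and all $E\in S$.
\end{prop}

We record a consequence first, and prove the proposition after two lemmas.

\begin{cor}\label{cor: exact}
A normal affine variety $X$ is valuatively log canonical if and only if it has an almost complement. If $S$ is a finite set of null divisors of an almost complement on $X$, then there is another almost complement with $A_{D_i}(E)=0$ for all $i$ and all $E\in S$.
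\end{cor}

\begin{proof}
If $X$ is valuatively log canonical, use Remark~\ref{rmk: affine} and Proposition~\ref{prop: criterion} with $S=\emptyset$. Conversely, given $D_\bullet$, the divisors $D_i+\epsilon_iG$ are effective and anticanonical. They show that $X$ is valuatively log canonical and that $S$ satisfies the hypothesis of the proposition with $a=\delta_n/2$.
\end{proof}

\begin{lem}\label{lem: model}
Let $V$ be normal and projective over an affine variety. There is a projective birational morphism $Y_0\to V$ with $Y_0$ $\QQ$-factorial and klt, such that $\Delta_{Y_0}\geq 0$ whenever $\Delta\geq 0$ and $K_V+\Delta$ is $\QQ$-Cartier. In particular $A_\Delta\leq A_{Y_0}$ for such $\Delta$, and every almost complement on $V$ pulls back to an almost complement on $Y_0$.
\end{lem}

\begin{proof}
Let $Y_0$ be a minimal model over $V$ of a resolution. Then $-\Delta_{Y_0}\equiv_VK_{Y_0}$ is nef over $V$, so $\Delta_{Y_0}\geq 0$ by the negativity lemma. For the last assertion take $\Delta=D_i+\epsilon_iG$.
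\end{proof}

The next lemma is the rounding procedure.

\begin{lem}\label{lem: round}
Let $X$ be a normal affine variety of dimension $n$, and put $\delta=\delta_n$. Let $D$ be a sub-klt anticanonical divisor with $D\geq-G$ for a $\QQ$-divisor $G\geq 0$. Let $S$ be a finite set of divisors over $X$ with $A_D(E)<\delta$ for $E\in S$. Then there is a sub-lc anticanonical divisor $D^+\geq-(1+1/\delta)G$ with $A_{D^+}(E)=0$ for all $E\in S$.
\end{lem}

\begin{proof}
Let $Y\to X$ be a projective log resolution on which the members of $S$ appear, and write $D_Y=\sum b_jE_j$, so that $b_j<1$. Define $\Theta=\sum\theta_jE_j$ and $\Gamma=\sum\gamma_jE_j$ by
\[
(\theta_j,\gamma_j)=
\begin{cases}
\big((1+\delta)b_j-\delta,\ 1\big)&\text{if }b_j>1-\delta,\\
\big((1+\delta)b_j,\ 0\big)&\text{if }0\leq b_j\leq 1-\delta,\\
\big(0,\ (1+1/\delta)b_j\big)&\text{if }b_j<0.
\end{cases}
\]
Then $0\leq\theta_j<1$, so $(Y,\Theta)$ is klt. Moreover $\theta_j>1-2\delta$ whenever $\gamma_j=1$. Since $\Theta+\delta\Gamma=(1+\delta)D_Y$, we have
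\begin{equation}\label{eq: opposite}
K_Y+\Theta\sim_\QQ-\delta(K_Y+\Gamma).
\end{equation}

Run a $(K_Y+\Theta)$-MMP over $X$. It ends with a $\QQ$-factorial klt pair $(Y',\Theta')$ such that $K_{Y'}+\Theta'$ is semiample. Let $\Gamma'$ be the pushforward of $\Gamma$, and let $\Gamma'_+$ be its positive part. The divisor $\Gamma'_+$ is reduced and $(1-2\delta)\Gamma'_+\leq\Theta'$. By \eqref{eq: ACC} the pair $(Y',\Gamma'_+)$ is lc, so $\Gamma'$ is sub-lc.

By \eqref{eq: opposite}, the divisor $-(K_{Y'}+\Gamma')$ is semiample. Choose a general effective $M\sim_\QQ-(K_{Y'}+\Gamma')$, so that $\Gamma'+M$ is sub-lc and anticanonical. Its pushforward $D^+$ to $X$ is sub-lc and anticanonical, and $D^+\geq-(1+1/\delta)G$.

The MMP does not decrease log discrepancies with respect to $\Theta$. By \eqref{eq: opposite}, it therefore does not increase those with respect to $\Gamma$. For $E\in S$ we obtain
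\[
0\leq A_{D^+}(E)\leq A_{\Gamma'}(E)\leq A_\Gamma(E)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: criterion}]
We may assume that $a$ is positive and rational. Let $\pi\colon Y\to X$ be a projective resolution on which the members of $S$ appear. Set
\[
B_Y=(1-a)\sum_{E\in S}E-c\sum_jE_j,\qquad L=-(K_Y+B_Y),
\]
where the $E_j$ are the remaining exceptional prime divisors. By Lemma~\ref{lem: model}, we can choose the integer $c$ so large that $\Delta_Y\geq B_Y$ for every $\Delta$ occurring in the hypothesis. The hypothesis then gives, for every divisor $F$ over $X$,
\[
\inf\{\ord_FR\mid 0\leq R\sim_\QQ L\}\leq A_{B_Y}(F).
\]

We now use the standard approximation by asymptotic multiplier ideals (\cite[Chapter~11]{Laz04}). For $mL$ integral, let $\cJ_m=\cJ(\|mL\|)$. By subadditivity, the base ideal of $|pmL|$ is contained in $\cJ_m^p$ for every $p\geq1$. Hence
\begin{equation}\label{eq: J}
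\ord_F\cJ_m\leq mA_{B_Y}(F)\quad\text{for all }F.
\end{equation}
Let $H$ be very ample on $Y$. Since $Y$ is birational over the affine variety $X$, there is an effective divisor $G\sim K_Y+(n+1)H$. By Nadel vanishing and Castelnuovo--Mumford regularity over $X$, the sheaf $\cO_Y(mL+G)\otimes\cJ_m$ is globally generated. Let $R_m\in|mL+G|$ be the divisor of a general section of it. By \eqref{eq: J} and Bertini's theorem, $B_Y+\frac1mR_m$ is sub-lc. Therefore the divisors
\[
D_m=\pi_*\big(B_Y+\tfrac1mR_m-\tfrac1mG\big)
\]
form an almost complement, and $A_{D_m}(E)\leq a+\frac1m\ord_EG$ for $E\in S$. Make them sub-klt by Remark~\ref{rmk: klt}~(b), and apply Lemma~\ref{lem: round} for all large $m$.
\end{proof}

\section{The Du Bois property}

We first establish a subadjunction theorem for the centers of an almost complement, and then prove Theorem~\ref{thm: main} by induction on the dimension. The following lemma supplies the model on which adjunction is performed.

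\begin{lem}\label{lem: cover}
Let $D_\bullet$ be an almost complement on a normal affine variety $X$, and let $Y_0\to X$ be as in Lemma~\ref{lem: model}. Let $E$ be a null divisor with center $W$, and let $T$ be a finite union of centers with $W\not\subset T$. Then there are a projective birational morphism $\pi\colon Y\to X$ and a reduced divisor $\Gamma\geq E$ on $Y$ such that the following holds.
\begin{enumerate}[leftmargin=*]
\item[(i)] $(Y,\Gamma)$ is $\QQ$-factorial and dlt, and all its lc places are null.
\item[(ii)] $\pi^{-1}(T)$ is a union of components of $\Gamma$.
\item[(iii)] Every $\pi$-exceptional prime divisor lies in $\Gamma$ or is a divisor on $Y_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y_*\to X$ be any $\QQ$-factorial klt model on which $D_\bullet$ is an almost complement, with $G$ principal. For fixed rational $0<c<1$ and $i\gg 0$, the divisor
\begin{equation}\label{eq: Delta}
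\Delta=(1-c)(D_{i,Y_*}+\epsilon_iG)
\end{equation}
is effective, and it is klt because $A_\Delta(P)\geq cA_{Y_*}(P)-\epsilon_i\ord_PG$ for all $P$. It satisfies $K_{Y_*}+\Delta\sim_\QQ cK_{Y_*}$. Finitely many given null divisors have $A_\Delta<1/2$ once $c$ is small and $i$ is large.

Choose finitely many null divisors whose centers have union $T$. Using \eqref{eq: Delta} on $Y_0$, we extract them together with $E$. We obtain a $\QQ$-factorial klt model $\pi_1\colon Y_1\to X$ containing $E$ and a reduced divisor $F_1$ with null components and $\pi_1(F_1)=T$. The sequence $D_\bullet$ is an almost complement on $Y_1$. Fix an effective ample divisor $H$ on $Y_1$.

\medskip

\noindent{\bf Claim.} For some rational $s>0$, the stable base locus $\mathbf B(sH-F_1)$ contains $\pi_1^{-1}(T)\setminus F_1$.

\begin{proof}[Proof of the claim]
Choose $0\neq g\in\cO(X)$ with $H\leq\pi_1^*\dv g$. Let $y$ be a closed point of $\pi_1^{-1}(T)\setminus F_1$, and pick a closed point $y'\in F_1$ with the same image in $X$. Let $P$ and $P'$ be divisors over $Y_1$ with centers $y$ and $y'$. They have the same closed point of the normal variety $X$ as center. By Izumi's theorem (\cite{Ree89}), there is $\kappa>0$ with $\ord_P\geq\kappa\ord_{P'}$ on $\cO(X)$.

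Suppose that $y\notin\mathbf B(sH-F_1)$. For some divisible $m$ there is a rational function $\varphi$ such that $\dv\varphi+msH-mF_1$ is effective and misses $y$. Then $\ord_P\varphi\leq 0$ and $\dv(\varphi g^{ms})\geq mF_1$. In particular $\varphi g^{ms}\in\cO(X)$, and
\[
ms\ord_Pg\geq\ord_P(\varphi g^{ms})\geq\kappa m\ord_{P'}F_1.
\]
This fails for small $s$, since $\ord_{P'}F_1>0$. Thus the increasing closed sets $\mathbf B(\frac1kH-F_1)$, $k\geq 1$, cover the closed points of $\pi_1^{-1}(T)\setminus F_1$. As $\CC$ is uncountable, one of them contains this set.
\end{proof}

Take $\Delta$ as in \eqref{eq: Delta} on $Y_1$, with $c$ so small that $sH-2cK_{Y_1}$ is ample and $\Delta\geq\frac12F_1$. Add to $\Delta-\frac12F_1$ a general effective divisor that is $\QQ$-linearly equivalent to $\frac12(sH-2cK_{Y_1})$. This gives a klt pair $(Y_1,\Theta)$ with
\[
K_{Y_1}+\Theta\sim_\QQ\tfrac12(sH-F_1).
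\]
Run its MMP over $X$ with scaling of $H$. Let $Y_j\dashrightarrow Y_{j+1}$ be a step with extremal ray $R$, and let $F_j$ and $H_j$ be the pushforwards of $F_1$ and $H$. The scaling gives $H_j\cdot R>0$, and hence $F_j\cdot R>sH_j\cdot R>0$.

For a flip, it follows that the flipped curves lie in $F_{j+1}$. For a divisorial contraction, the pullback of $F_{j+1}$ contains the contracted divisor, whose image therefore lies in $F_{j+1}$. In both cases the inverse map restricts to an open immersion $Y_{j+1}\setminus F_{j+1}\to Y_j\setminus F_j$. The divisor $E$ is not contracted, because $W\not\subset T$.

Let $Y'$ be the last model and $F'$ the pushforward of $F_1$. Since $K_{Y'}+\Theta'$ is semiample, $Y'\setminus F'$ embeds into $Y_1\setminus(F_1\cup\mathbf B(sH-F_1))$. By the claim, $F'$ is the full preimage of $T$.

The components of $E+F'$ are null. Hence $D_{i,Y'}\geq E+F'-\epsilon_i'G'$ for a fixed divisor $G'\geq 0$ and numbers $\epsilon_i'\to0$. For every divisor $P$ over $X$ this gives
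\[
0\leq A_{D_i}(P)\leq A_{E+F'}(P)+\epsilon_i'\ord_PG'.
\]
So $(Y',E+F')$ is lc, and its lc places are null. Let $(Y,\Gamma)$ be a $\QQ$-factorial dlt modification of this pair. Then (i) and (iii) hold by construction, and (ii) holds because $F'$ is $\QQ$-Cartier.
\end{proof}

\begin{cor}\label{cor: branch}
Let $W$ be a center of an almost complement on a normal affine variety $X$.
\begin{enumerate}[leftmargin=*]
\item[(i)] The intersection of $W$ with another center is a finite union of centers.
\item[(ii)] There is a finite union of centers $\Xi\subsetneq W$ such that the normalization of $W$ is bijective over $W\setminus\Xi$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) We may assume that the other center $T$ does not contain $W$. In Lemma~\ref{lem: cover}, the set $E\cap\pi^{-1}(T)$ is a union of lc centers of $(Y,\Gamma)$, and it maps onto $W\cap T$.

(ii) The points of $W$ with at least two geometric preimages in the normalization form a constructible set. Let $\xi$ be a generic point of its closure. There are an \'etale morphism $X'\to X$, with $X'$ affine and irreducible, and a point $\xi'$ over $\xi$ that lies on two components $W_1\neq W_2$ of $W\times_XX'$. The pullback $D_\bullet'$ of the almost complement is an almost complement, and $W_1$ and $W_2$ are centers of it. By (i), some null divisor $P'$ has a center that contains $\xi'$ and lies in $W_1\cap W_2$.

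Write $\ord_{P'}|_{\CC(X)}=e\ord_P$. Then $A_{D_i'}(P')=eA_{D_i}(P)$, so $P$ is null. Its center contains $\xi$ and is a proper subset of $W$. Let $\Xi$ be the union of these centers for the finitely many points $\xi$.
\end{proof}

Next we descend almost complements along fibrations. In the second case of the proof we push divisors forward from a multisection and divide by the degree, as in the canonical bundle formulas for finite and generically finite morphisms of \cite{FG12,HL21}.

\begin{prop}\label{prop: descent}
Let $f\colon V\to Z$ be a contraction of normal varieties with $Z$ affine, and let $D_\bullet$ be an almost complement on $V$. Let $P_1,\dots,P_r$ be null divisors whose centers do not dominate $Z$. Then $Z$ has an almost complement such that the images of these centers are centers of it.
\end{prop}

\begin{proof}
We may assume that $\dim Z>0$, and we use induction on $\dim V$. By Lemma~\ref{lem: model} and Remark~\ref{rmk: klt}, we may assume that $V$ is $\QQ$-factorial and klt, and that the $D_i$ are sub-klt.

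\medskip

\noindent\emph{Case 1: $K_V$ is not pseudo-effective over $Z$.} Almost complements push forward under birational contractions. After a $K_V$-MMP over $Z$, we may therefore assume that there is a Mori fibre space $h\colon V\to U$ over $Z$.

Choose an ample Cartier divisor $H\geq0$ on $U$ such that $-K_V+h^*H$ is ample. For small rational $c>0$, there is an effective $M\sim_\QQ-K_V+h^*H-cG$ such that $(V,M+cG)$ is klt. Then $D^0=M+cG-h^*H$ is sub-klt and anticanonical. For $i\gg0$, replace $D_i$ by $(1-t_i)D_i+t_iD^0$ with $t_i=\epsilon_i/c$, and adjust $G$ and $\epsilon_i$. The $P_j$ remain null, and $D_i$ now has effective horizontal part over $U$.

Lemma~\ref{lem: cbf} gives sub-klt anticanonical divisors $C_i$ on $U$ with
\[
A_{C_i}(Q)\leq a_{D_i}(Q)+\epsilon_i\ord_QH\quad\text{for all }Q.
\]
If $Q$ is a prime divisor on $U$, choose a prime divisor $P$ on $V$ dominating it. Then $a_{D_i}(Q)\leq A_{D_i}(P)\leq1+\epsilon_i\ord_PG$. Hence $C_\bullet$ is an almost complement. Each $\ord_{P_j}$ restricts to a positive multiple of a divisorial valuation of $\CC(U)$, and this valuation is null for $C_\bullet$. We conclude by the induction hypothesis for $U\to Z$.

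\medskip

\noindent\emph{Case 2: $K_V$ is pseudo-effective over $Z$.} The divisor $-K_V\sim_\QQ D_i$ is also pseudo-effective over $Z$. So the canonical divisor of the generic fibre is numerically trivial, and hence torsion by \cite[Theorem~4.2]{Amb05}. Thus $V$ has a vertical anticanonical divisor $D^0$. After subtracting the pullback of a principal divisor, we may assume that $D^0\leq0$; then $D^0$ is sub-klt. Write
\[
D_i=D^0+\dv\varphi_i,\qquad\varphi_i\in\CC(V)^*\otimes\QQ.
\]
Note that $\dv\varphi_i\geq-\epsilon_iG$.

Let $Q_j$ be the divisor over $Z$ induced by $P_j$. We check the hypothesis of Proposition~\ref{prop: criterion} for $S=\{Q_1,\dots,Q_r\}$. Fix a divisor $F$ over $Z$. Let $\cQ$ consist of $F$, the $Q_j$, and the finitely many prime divisors $Q$ on $Z$ with $a_{D^0}(Q)>1$. Choose projective resolutions $Z'\to Z$ and $V'\to V$, with a morphism $f'\colon V'\to Z'$, such that
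\begin{itemize}[leftmargin=*]
\item the members of $\cQ$ appear on $Z'$, and
\item the $P_j$, and a divisor computing $a_{D^0}(Q)$ for each $Q\in\cQ$, appear on $V'$.
\end{itemize}
Let $G'$ be the pullback of $G$, let $H$ be very ample on $V'$, and put $k=\dim V-\dim Z$. For $Q\in\cQ$, we let $P$ and $P'$ run over the prime divisors of $V'$ that map onto $Q$.

We first show that
\begin{equation}\label{eq: constant}
\ord_P(\varphi_i)/m_P-\ord_{P'}(\varphi_i)/m_{P'}=O(\epsilon_i).
\end{equation}
If $k=0$, there is only one $P$. Otherwise we work over the local ring of $Q$, and write $(C\cdot P)$ for the degree of $C\cdot H^{k-1}$ on the component $P$ of the special fibre. Let $R_i$ be the horizontal part of $\dv\varphi_i$. Since $R_i\geq-\epsilon_iG'$, the numbers $(R_i\cdot P)/\epsilon_i$ are bounded from below. Also $\sum_Pm_P(R_i\cdot P)=0$, because $R_i$ is $\QQ$-linearly trivial on the generic fibre. Hence $(R_i\cdot P)=O(\epsilon_i)$, and so
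\[
\sum_{P'}\ord_{P'}(\varphi_i)\,(P'\cdot P)=O(\epsilon_i)\quad\text{for all }P.
\]
The special fibre is connected. By Zariski's lemma, the kernel of the matrix $(P'\cdot P)$ is spanned by the vector $(m_P)$. This proves \eqref{eq: constant}.

Let $\Lambda\subset V'$ be an intersection of $k$ very general hyperplane sections for $H$, and let $d$ be the degree of $\Lambda\to Z'$. Define $\psi_i\in\CC(Z)^*\otimes\QQ$ as the $d$-th root of the norm of $\varphi_i|_\Lambda$. On $Z'$ we have
\begin{equation}\label{eq: norm}
\dv\psi_i=\tfrac1df'_*\big((\dv\varphi_i)|_\Lambda\big)\geq-\tfrac{\epsilon_i}{d}f'_*(G'|_\Lambda).
\end{equation}
As $\Lambda$ is very general, the horizontal components of the divisors $\dv\varphi_i$ do not contribute to the coefficient of any $Q\in\cQ$. Thus $\ord_Q\psi_i$ is a convex combination of the numbers $\ord_P(\varphi_i)/m_P$, with weights $m_P\deg(P\cap\Lambda\to Q)/d$.

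By Lemma~\ref{lem: cbf}, there are anticanonical divisors $C_i$ on $Z$ with $A_{C_i}\leq a_{D^0}$ everywhere and $A_{C_i}\geq a_{D^0}-\epsilon_i$ on $\cQ$. Put $\Delta_i=C_i+\dv\psi_i$. By \eqref{eq: constant}, for $Q\in\cQ$,
\begin{equation}\label{eq: min}
A_{\Delta_i}(Q)=\min_P\frac{A_{D^0}(P)-\ord_P\varphi_i}{m_P}+O(\epsilon_i)=\min_P\frac{A_{D_i}(P)}{m_P}+O(\epsilon_i).
\end{equation}
Hence $\liminf_iA_{\Delta_i}(F)\geq0$ and $A_{\Delta_i}(Q_j)\to0$.

It remains to make $\Delta_i$ effective. Let $Q$ be a prime divisor on $Z$. If $Q\in\cQ$, then \eqref{eq: min} gives $A_{\Delta_i}(Q)\leq1+O(\epsilon_i)$, because one of the $P$ is a divisor on $V$. If $Q\notin\cQ$, then the coefficient of $Q$ in $C_i$ is nonnegative, and \eqref{eq: norm} applies. So there is a fixed $0\neq g\in\cO(Z)$ such that $\Delta_i+\epsilon_i\dv g$ is effective for all $i$. For $i\gg0$, these divisors verify the hypothesis of Proposition~\ref{prop: criterion} for $F$.
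\end{proof}

\begin{thm}\label{thm: subadj}
Let $D_\bullet$ be an almost complement on a normal affine variety $X$. Let $W$ be a center, and let $T$ be a finite union of centers with $W\not\subset T$. Then there are a finite surjective morphism $\nu\colon Z\to W$ from a normal variety, and an almost complement on $Z$, such that $\nu^{-1}(T)$ is a finite union of centers.
\end{thm}

\begin{proof}
Take $E$ and $\pi\colon(Y,\Gamma)\to X$ as in Lemma~\ref{lem: cover}, and put $F=\pi^{-1}(T)$. By Corollary~\ref{cor: exact}, we may replace $D_\bullet$ so that $A_{D_i}$ vanishes on the components of $\Gamma$. By Lemmas~\ref{lem: cover}~(iii) and~\ref{lem: model}, we can then write
\[
D_{i,Y}=\Gamma+R_i,\qquad R_i\geq-\epsilon_iG_1,
\]
where $G_1\geq0$ is fixed, and neither $R_i$ nor $G_1$ has a component in common with $\Gamma$.

The divisor $E$ is normal. By adjunction, $(K_Y+\Gamma)|_E=K_E+\Gamma_E$, where $\Gamma_E\geq0$ contains each component of $F\cap E$ with coefficient one. The divisors $\Gamma_E+R_i|_E$ are anticanonical and sub-lc, again by adjunction, and they are at least $\Gamma_E-\epsilon_iG_1|_E$. So they form an almost complement on $E$ for which the components of $F\cap E$ are null.

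Let $E\to Z\xrightarrow{\nu}W$ be the Stein factorization. Since $F\cap E$ is the full preimage of $T$ in $E$, its image in $Z$ is $\nu^{-1}(T)\neq Z$. Now apply Proposition~\ref{prop: descent}.
\end{proof}

The last preparation concerns the open stratum.

\begin{lem}\label{lem: open}
Let $S$ be a finite set of null divisors of an almost complement on a normal affine variety $X$ of dimension $n$. Then there are an almost complement for which $S$ consists of null divisors, and a finite union $N$ of its centers, such that $N$ contains the centers of the members of $S$ and $(X,N)$ is Du Bois.
\end{lem}

\begin{proof}
By Corollary~\ref{cor: exact}, we may assume that $A_{D_i}$ vanishes on $S$. Let $\cD$ be the set of effective anticanonical divisors $\Delta$ with $A_\Delta\leq0$ on $S$. It is closed under rational convex combinations and contains $\Delta_i=D_i+\epsilon_iG$.

Let $Y_0$ be as in Lemma~\ref{lem: model}. For $mK_{Y_0}$ Cartier, consider the sections of $-mK_{Y_0}$ that vanish to order at least $mA_{Y_0}(E)$ along each $E\in S$, and let $\fb_m$ be their base ideal. The members of $\cD$ are the pushforwards of the divisors $\frac1m\dv s$ of the nonzero such sections $s$. Hence, for every divisor $F$ over $X$,
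\[
\alpha(F):=\sup_{\Delta\in\cD}A_\Delta(F)=A_{Y_0}(F)-\ord_F(\fb_\bullet).
\]
The divisors $\Delta_i$ show that $\alpha\geq 0$.

The image in $X$ of the non-klt locus of $(Y_0,\fb_m^{1/m})$ stabilizes, for $m$ sufficiently divisible, to a closed set $N\subsetneq X$. It contains the centers of the members of $S$. Every $\Delta\in\cD$ is non-klt along $N$, and a general section gives $\Delta^0\in\cD$ that is klt outside $N$.

\medskip

\noindent\emph{Step 1: $(X,N)$ is Du Bois.} Let $\rho\colon\widetilde X\to X$ be a log resolution of $(X,\Delta^0+G)$ and of $\cI_N$, and let $\Sigma=\rho^{-1}(N)$, a reduced divisor. There are rational $c>0$ and $C>1$ such that $\Delta^0_{\widetilde X}+c\rho^*G-C\Sigma$ is sub-klt. Choose $i$ with $\epsilon_i\leq c/C$, and put $\Delta=\frac1C\Delta^0+(1-\frac1C)\Delta_i\in\cD$. For every divisor $F$ over $X$,
\[
A_\Delta(F)+\ord_F\Sigma\geq\tfrac1C\big(A_{\Delta^0}(F)-c\ord_FG+C\ord_F\Sigma\big)>0.
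\]
So, on a log resolution $\mu\colon X'\to\widetilde X$ of $\Delta$, we have $\lfloor\Delta_{X'}\rfloor\leq\mu^*\Sigma$. By (D2), (D3) and local vanishing for multiplier ideals, we obtain maps
\[
\cI_N\to\DB_{X,N}\to R\rho_*\cO_{\widetilde X}(-\Sigma)\to R(\rho\mu)_*\cO_{X'}(-\lfloor\Delta_{X'}\rfloor)\simeq\cJ(X,\Delta)\subset\cI_N.
\]
The composite is the identity at the generic point, and hence everywhere. By (D4), the pair $(X,N)$ is Du Bois.

\medskip

\noindent\emph{Step 2: each component $W$ of $N$ is the center of a divisor $F_W$ with $\alpha(F_W)<\delta_n$.} Let $U\subset X$ be an affine open set that meets $W$ and no other component of $N$. Choose a morphism $U\to\mathbb A^{\dim W}$ whose restriction to $W\cap U$ is dominant. Let $\overline Y$ be the geometric generic fibre of $Y_0\times_XU\to\mathbb A^{\dim W}$. It is a disjoint union of klt varieties. The divisors over $\overline Y$ restrict to the divisors over $U$ that dominate $\mathbb A^{\dim W}$, with the same log discrepancy and the same orders on the ideals $\fb_m$.

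Since $\alpha\geq0$, \eqref{eq: lct} shows that $\lct(\fb_\bullet)\geq1$ on $\overline Y$. Since no pair $(Y_0,\fb_m^{1/m})$ is klt over the generic point of $W$, equality holds. By Theorem~\ref{thm: Xu}, the function $\alpha(w)=A_{\overline Y}(w)-w(\fb_\bullet)$ vanishes at a nontrivial quasi-monomial valuation $v$. The center of $v$ lies over $N$.

View $v$ as an interior point of a simplicial cone of monomial valuations. On this cone $\alpha$ is convex and homogeneous, so it is Lipschitz near $v$. By Dirichlet's approximation theorem, there are an integer $q\geq1$ and an integral point $p$ of the open cone with $|p-qv|$ arbitrarily small. Then $\alpha(p)=q\,\alpha(p/q)$ is arbitrarily small. The valuation $p$ is a positive integral multiple of the order along a divisor with the same center as $v$. This gives a divisor $F_W$ over $X$ with $\alpha(F_W)<\delta_n$. Its center lies in $W$ and dominates $\mathbb A^{\dim W}$, so it equals $W$.

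\medskip

The members of $\cD$ now verify the hypothesis of Proposition~\ref{prop: criterion} for $S\cup\{F_W\}_W$. This gives the required almost complement.
\end{proof}

\begin{thm}\label{thm: DB}
Let $X$ be a normal affine variety with an almost complement, and let $T$ be a finite, possibly empty, union of centers. Then $(X,T)$ is Du Bois.
\end{thm}

\begin{proof}
We use induction on $\dim X$, the case of a point being trivial. By Lemma~\ref{lem: open}, we may change the almost complement so that $T$ remains a union of centers, and so that there is a finite union of centers $N\supset T$ with $(X,N)$ Du Bois. By (D1) and (D2), it suffices to prove that $\DB_{N,T}$ is concentrated in degree zero. We prove this for all finite unions of centers $N\supset T$, by noetherian induction on $N$. It is clear if $N=T$.

Otherwise, let $W$ be a component of $N$ that is not contained in $T$. Let $N'$ be the union of $T$, the other components of $N$, and the set $\Xi$ of Corollary~\ref{cor: branch}~(ii). Then $N'$ is a finite union of centers that does not contain $W$. By (D1) and the noetherian induction, it remains to treat $\DB_{N,N'}$.

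Let $W^\nu$ be the normalization of $W$, and let $\partial\subset W^\nu$ be the preimage of $N'$. The finite morphism $W^\nu\to N$ is bijective over $N\setminus N'$. By (D3), the complex $\DB_{N,N'}$ is the direct image of $\DB_{W^\nu,\partial}$. So it is enough to show that $(W^\nu,\partial)$ is Du Bois.

Theorem~\ref{thm: subadj} gives a finite surjective morphism $\tau\colon Z\to W^\nu$ with $Z$ normal, such that $\partial_Z=\tau^{-1}(\partial)$ is a finite union of centers of an almost complement. Since $\dim Z<\dim X$, the pair $(Z,\partial_Z)$ is Du Bois. The normalized trace maps $\tau_*\cI_{\partial_Z}$ to $\cI_\partial$, and it is a left inverse of the composite
\[
\cI_\partial\to\DB_{W^\nu,\partial}\to\tau_*\DB_{Z,\partial_Z}\simeq\tau_*\cI_{\partial_Z}.
\]
By (D4), the pair $(W^\nu,\partial)$ is Du Bois.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
The statement is local, so we may assume that $X$ is affine. Every anticanonical divisor $\Delta\geq B$ satisfies $A_\Delta(E_j)\leq A_{X,B}(E_j)<\delta_n$. By Remark~\ref{rmk: affine} and Proposition~\ref{prop: criterion}, there is an almost complement for which all $E_j$ are null. Let $T$ be the union of their centers. By Theorem~\ref{thm: DB}, both $(X,\emptyset)$ and $(X,T)$ are Du Bois. By (D1), so is $T$.
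\end{proof}

\section{Applications}\label{sec: appl}

\subsection{Subadjunction}
Theorem~\ref{thm: subadj} produces an almost complement on a finite cover of a center. To remove the cover, we use the boundary introduced in \cite[Lemma~1.1]{FG12}, in its version for sub-pairs from \cite[Theorem~4.5]{HL21}.

\begin{lem}\label{lem: finite}
Let $\tau\colon Z\to U$ be a finite surjective morphism of normal affine varieties. If $Z$ has an almost complement, then so does $U$.
\end{lem}

\begin{proof}
Let $d$ be the degree of $\tau$ and $R\geq0$ its ramification divisor. The divisors $C_i=\frac1d\tau_*(D_i+R)$ are anticanonical, and $C_i\geq-\frac{\epsilon_i}{d}\tau_*G$. The same formula, applied to a higher model of $U$ and its normalization in $\CC(Z)$, gives the crepant pullback of $C_i$. Hence, for every divisor $Q$ over $U$,
\[
A_{C_i}(Q)=\frac1d\sum_{P}[\CC(P):\CC(Q)]\,A_{D_i}(P)\geq0,
\]
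where $P$ runs over the divisors lying over $Q$.
\end{proof}

\begin{thm}
Let $(X,B)$ be a valuatively log canonical pair of dimension $n$, and let $W$ be the center of a divisor $E$ with $A_{X,B}(E)<\delta_n$. Then the normalization of $W$ is valuatively log canonical.
\end{thm}

\begin{proof}
We may assume that $X$ is affine. As in the proof of Theorem~\ref{thm: main}, $W$ is a center of an almost complement. Apply Theorem~\ref{thm: subadj} with $T=\emptyset$, then Lemma~\ref{lem: finite} and Corollary~\ref{cor: exact}.
\end{proof}

\subsection{Images of potentially log canonical varieties}
Let $V$ be a klt variety that is projective over an affine variety $Z$. Following Choi and Park (\cite{CP16}), we say that $V$ is \emph{potentially log canonical} over $Z$ if
\[
\inf\{\ord_FR\mid 0\leq R\sim_\QQ-K_V+H\}\leq A_V(F)
\]
for every ample $\QQ$-divisor $H$ and every divisor $F$ over $V$. This holds if $-K_V$ is nef over $Z$, but it also allows $-K_V$ to have a nonempty diminished base locus.

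\begin{thm}
Let $f\colon V\to Z$ be a projective surjective morphism onto a normal affine variety. If $V$ is klt and potentially log canonical over $Z$, then $Z$ is valuatively log canonical. In particular, $Z$ is Du Bois.
\end{thm}

\begin{proof}
Choose an effective ample divisor $H$ such that $K_V+\frac12H\sim_\QQ G_0$ for some $G_0\geq0$. Let $0<\epsilon<\frac12$ be rational. By \eqref{eq: lct}, the base ideals of $-K_V+\epsilon H$ have log canonical threshold at least one. So there is an effective $R\sim_\QQ-K_V+\epsilon H$ such that $(V,(1-\epsilon)R)$ is klt. The divisor
\[
(1-\epsilon)R-\epsilon G_0-\epsilon(\tfrac12-\epsilon)H
\]
is sub-klt and anticanonical. Letting $\epsilon\to0$, we obtain an almost complement on $V$. Apply Proposition~\ref{prop: descent} and Lemma~\ref{lem: finite} to the Stein factorization of $f$. The conclusion follows from Corollary~\ref{cor: exact} and Theorem~\ref{thm: main}.
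\end{proof}

\end{document}
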